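\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{CONJ}[THM]{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hj}{\mathbb H}
\newcommand{\Pj}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\KF}{K_{\F}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\pr}{pr}
\numberwithin{equation}{section}

\begin{document}
\title[Correspondences of codimension one foliations]{Algebraic correspondences of codimension one holomorphic foliations}
\author{Claude}
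\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue for foliations of Margulis' commensurator criterion. A foliation on a projective surface with infinitely many algebraic self-correspondences is virtually transversely additive or comes from a Shimura variety. The same holds in every dimension for purely transcendental transversely projective foliations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper is about the multivalued algebraic symmetries of codimension one foliations on complex projective manifolds.

\subsection{Earlier works}
A foliation is \emph{virtually transversely additive} if a closed rational $1$-form defines it on some generically finite cover. Cantat and Favre \cite{CF} showed that this holds for every foliated surface with infinitely many birational symmetries, and Favre and Pereira \cite{FP} treated non-invertible maps. Lo Bianco, Pereira, Rousseau and Touzet \cite[Theorem 1]{LPRT} reached the same conclusion in all dimensions for transversely projective foliations whose rational endomorphisms have infinite transverse action.

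Rational maps miss the Hecke correspondences, which are the natural symmetries of the foliations on Shimura varieties. By a theorem of Margulis \cite{Ma}, a hyperbolic curve with infinitely many \emph{\'etale} self-correspondences is arithmetic; see also \cite{Mo}. For differential equations, correspondences that fix the independent variable have been studied in model theory, by Hrushovski in order one (see \cite{FM}) and in \cite{FS,CFN} for uniformizing equations. The correspondences below may ramify, and need not preserve a fibration or a polarization.

\subsection{Arithmetic foliations}
A \emph{self-correspondence} of $(X,\F)$ is an irreducible subvariety $Z\subset X\times X$ whose projections $q_1,q_2$ are dominant and generically finite and satisfy $q_1^*\F=q_2^*\F$. Two foliations are \emph{commensurable} if they have a common pull-back under dominant generically finite rational maps.

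Let $B$ be a quaternion algebra over a totally real number field $E$, split at $r\ge1$ real places. Let $\Gamma\subset PB^\times=B^\times/E^\times$ be a torsion-free arithmetic subgroup acting on $\Hj^r$. Each embedding $\sigma:E\to\C$ gives a representation $\rho_\sigma:PB^\times\to\PGL_2(\C)$. We call a foliation \emph{arithmetic} if it is commensurable with
\begin{enumerate}
\item the horizontal (Riccati) foliation on $\Gamma\backslash(\Hj^r\times\Pj^1)$ defined by some $\rho_\sigma$, algebraized with regular singularities; or
\item a modular foliation $dz_i=0$ on $\Gamma\backslash\Hj^r$, with $r\geq2$.
\end{enumerate}

\begin{THM}\label{T:surface}
Let $\F$ be a foliation on a projective surface which is not virtually transversely additive. Then $\F$ has infinitely many self-correspondences if and only if it is arithmetic.
\end{THM}

Nothing is assumed about singularities, separatrices or transverse structures. Thus the Hilbert modular foliations and the tautological Riccati foliations over Shimura curves are recognized by their symmetries alone.

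\subsection{Transversely projective foliations}
A foliation is \emph{purely transcendental} if no algebraic curve through a very general point is tangent to it. Every foliation is the pull-back of a purely transcendental one, its transcendental part \cite[\S2.6]{LPRT}. The next result is the counterpart of \cite[Theorem 1]{LPRT} for correspondences.

\begin{THM}\label{T:proj}
Let $\F$ be a purely transcendental, transversely projective, codimension one foliation on a projective manifold. Assume that $\F$ is not virtually transversely additive. Then $\F$ has infinitely many self-correspondences if and only if it is arithmetic.
\end{THM}

\subsection{\'Etale models}
The birational classification of foliations, on which \cite{FP} rests, does not apply to correspondences directly, since ramified covers change the Kodaira dimension of a foliation. Our main step removes all ramification at once.

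\begin{THM}\label{T:etale}
A foliation without rational first integral on a projective surface is commensurable with a foliation on a smooth quasi-projective surface $Y$ all of whose self-correspondences are given by proper birational maps between finite \'etale covers of $Y$.
\end{THM}

The proof starts from an inequality (Proposition \ref{P:ineq}): because the leaves are transcendental, $\KF$ bounds the ramification of every correspondence. A fixed point argument turns this bound into a finiteness statement, provided that some nef class is invariant up to scalars. We look for such a class in the Picard--Manin space when all eigenvalue ratios of the reduced singularities are negative rational numbers, and by reduction modulo primes otherwise.

\subsection{Minimal quotients and functional equations}

\begin{COR}\label{C:min}
Let $\F$ be a codimension one foliation on a projective manifold $X$ which is transversely projective or a rational pull-back from a surface. Assume that its transcendental part is neither virtually transversely additive nor arithmetic. Then there is a foliated projective manifold $(X_0,\F_0)$ with the following property. If $(X',\F')$ and $(X,\F)$ have a common pull-back under dominant rational maps, then there is a unique dominant rational map $\pi:X'\dashrightarrow X_0$ with $\F'=\pi^*\F_0$.
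\end{COR}

\begin{COR}\label{C:ode}
Let $y(x)$ be a transcendental solution of an irreducible polynomial equation $P(x,y,y')=0$. Suppose that, for infinitely many non-constant algebraic functions $\varphi$, a branch of $y\circ\varphi$ is algebraic over $\C(x,y(x))$. Then the foliation defined by the equation is virtually transversely additive or arithmetic.
\end{COR}

The exponential illustrates the first case. The quasimodular function $E_2E_4/E_6$, as a function of $j$, illustrates the second.

\subsection{A conjecture}

\begin{CONJ}
Theorem \ref{T:proj} holds without assuming that $\F$ is transversely projective.
\end{CONJ}

Theorem \ref{T:surface} is the case of surfaces. By Theorems \ref{T:surface} and \ref{T:proj}, the general case would follow from the Cerveau--Lins Neto conjecture, as would \cite[Conjecture 4]{LPRT}. We do not prove these conjectures in dimension at least three.

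\subsection{Structure of the paper}
Section \ref{S:group} organizes the correspondences into a locally compact group. Section \ref{S:ram} bounds their ramification, and Section \ref{S:etale} proves Theorem \ref{T:etale}. Section \ref{S:structure} shows that a foliated surface with infinitely many self-correspondences is transversely projective. Section \ref{S:proofs} proves the remaining statements. References to \cite{LPRT} follow the numbering of the arXiv version.

\section{The commensurator of a foliation}\label{S:group}

\subsection{Definition}
Let $K=\C(X)$, let $\bar K$ be an algebraic closure, and let $\omega$ be a rational $1$-form defining $\F$. The \emph{commensurator} $G$ is the group of $\C$-automorphisms of $\bar K$ preserving the line $\bar K\omega$. It is locally compact, with compact open subgroup $U=\Gal(\bar K/K)$.

An element $g\in G$ defines a self-correspondence with function field $K\cdot gK$, and this identifies self-correspondences with $U\backslash G/U$. So there are finitely many exactly when $G$ is compact. By Galois descent, $\F$ is defined over the fixed field of any compact open subgroup of $G$. These fields are the function fields of the foliations commensurable with $\F$, and replacing $K$ by one of them does not change $G$.

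Being virtually transversely additive is invariant under commensurability, and so is being transversely projective \cite[Lemma 3.5]{LPRT}. Virtually transversely additive and transversely affine foliations are transversely projective. We will use two further known facts.
\begin{enumerate}
\item[(CF)] A foliated surface with infinitely many birational symmetries is virtually transversely additive (\cite{CF}; see \cite[Theorem 2.3]{LPRT}).
\item[(J)] A foliation with infinitely many invariant hypersurfaces has a non-constant rational first integral (Jouanolou and Ghys; see \cite[\S9.2]{LPRT}).
\end{enumerate}

The following is a known topological form of Dietzmann's lemma.

\begin{lemma}\label{L:dietz}
Let $\mathcal B\subset G$ be a union of compact subgroups which is stable under conjugation and meets finitely many cosets of $U$. Then $\mathcal B$ lies in a compact normal subgroup.
\end{lemma}
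\begin{proof}
Choose $b_1,\dots,b_r\in\mathcal B$ representing these cosets, and $n$ with all $b_i^n\in U$. In a word with letters in $\mathcal B$, any letter can be moved to either end at the cost of conjugating the others. Given a coset $\beta_1\cdots\beta_kU$, replace the last letter by some $b_i$, move it to the left, and repeat. This writes the coset as $b_{i_1}\cdots b_{i_k}U$. If $k>r(n-1)$, some $b_i$ occurs $n$ times. Moving these occurrences to the right and deleting them shortens the word. Hence $\langle\mathcal B\rangle U/U$ is finite.
\end{proof}

\subsection{Two criteria for a transverse structure}
Let $X$ be a surface. We say that $G$ \emph{preserves a fibration} if it preserves the algebraic closure of $\C(x)$ for some non-constant $x\in\bar K$. A projective structure on the fibers is \emph{rational} if the Schwarzian derivative along the fibers of its charts, with respect to an element of $\bar K$, belongs to $\bar K$.

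\begin{lemma}\label{L:criteria}
Suppose that $\F$ has no rational first integral and that $G$ is not compact. Then $\F$ is transversely projective if
\begin{enumerate}
\item $G$ fixes a non-constant $x\in\bar K$; or
\item $G$ preserves a fibration and a rational projective structure on its fibers.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v$ be the vector field tangent to $\F$ with $v(x)=1$, and let $u$ denote a local first integral.

(1) We follow Hrushovski. Infinitely many correspondences lie in one component $T$ of the threefold $\{x_1=x_2\}\subset X\times X$, and they are invariant under $(v,v)$. By (J), this vector field has a rational first integral $\phi=\phi(u_1,u_2)$ on $T$. It depends on both variables, as $\F$ has no rational first integral. The rational form $\phi_{u_1}du_1$ restricts to a closed form on a general level surface of $\phi$, and defines the pull-back of $\F$ there.

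(2) Take $s\in\bar K$ transcendental over $\C(x)$, and write $a=v(s)$ and $\omega=ds-a\,dx$. Let $w$ be a projective chart on the fibers, and put $R=\{w,s\}\in\bar K$. In the coordinates $(x,u)$ put $Q=\partial_x\{w,u\}$. The tensor
\[
 Q\,dx\otimes du^2=Q_0\,dx\otimes\omega^2,\qquad Q_0=v(R)+2a_sR+a_{sss},
\]
does not depend on the choices, so it is $G$-invariant. If $Q_0=0$, then $(\omega,\,-a_sdx,\,R\omega-a_{ss}dx)$ satisfies the Maurer--Cartan equations of $\mathfrak{sl}_2$, and $\F$ is transversely projective.

Otherwise let $b=\partial_x\log Q=v(\log Q_0)+2a_s$. The $2$-form $\partial_x\partial_u\log Q\,dx\wedge du=b_s\,dx\wedge\omega$ is invariant. If it vanishes, then $Q_0^{1/2}\exp(-\frac12\int b\,dx)\,\omega$ is closed and $\F$ is transversely affine. If not, the two tensors determine invariant forms $\omega_1\in\bar K^*\omega$ and $\omega_2\in\bar K^*dx$. Write $d\omega_i=c_i\,\omega_1\wedge\omega_2$. By (1) we may assume that the invariant functions $c_i$ are constant. Then $\theta=c_2\omega_1-c_1\omega_2$ is closed and $d\omega_1=\theta\wedge\omega_1$, so $\F$ is transversely affine.
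\end{proof}

\section{Ramification of correspondences}\label{S:ram}

In Sections \ref{S:ram}--\ref{S:structure}, $X$ is a smooth projective surface and $\F$ has no rational first integral. By (J) there are finitely many invariant curves. Until \S\ref{SS:tower} we assume that the singularities of $\F$ are reduced, so that every exceptional divisor over $X$ is invariant \cite{Br}.

\subsection{Inertia groups}
Let $\D$ be the set of divisorial valuations of $\bar K$, up to scaling, whose divisors are not $\F$-invariant. The group $G$ acts on $\D$. The $U$-orbits are profinite sets, indexed by the non-invariant irreducible curves of $X$, and we identify orbits with curves.

For $\nu\in\D$ and $g\in G$, let $I_g(\nu)\simeq\hat\Z$ be the inertia group of $\nu$ over $gK$, and let $t_g(\nu)>0$ generate $\nu(gK^*)$. Put
\[
 e_{g,h}=[I_h:I_g\cap I_h].
\]
This is the ramification index of $gK\cdot hK$ over $hK$. If $I_g\subset I_h$, then $t_h=e_{g,h}t_g$. In particular
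\begin{equation}\label{E:t}
 I_g=I_h\ \Rightarrow\ t_h=t_g,\qquad I_g\subsetneq I_h\ \Rightarrow\ t_h\le 2(e_{g,h}-1)t_g .
\end{equation}

Suppose that a symmetry $\tau$ of a foliated surface fixes a non-invariant curve pointwise. Near a general point of the curve every leaf crosses it, so
\begin{equation}\label{E:inner}
 u\circ\tau=u\quad\text{for every local first integral }u.
\end{equation}

\subsection{The ramification inequality}
The count of sections in the next proof is the one used in the algebraicity criteria of Bost \cite{Bo} and Bogomolov--McQuillan \cite{BM}. We apply it to all the branches of a correspondence together.

\begin{prop}\label{P:ineq}
Let $h\in G$, and let $q:Z\to X$ be a smooth projective model of a finite extension $M$ of $K\cdot hK$. For a non-invariant curve $E'\subset Z$, let $e(E')$ be the ramification index of $q$. Then
\[
 q^*\KF-\sum_{E'}\big(e_{1,h}(E')-1\big)\,e(E')\,E'
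\]
is pseudo-effective.
\end{prop}
\begin{proof}
The assertion is stable under push-forward. So we may assume that $M/hK$ is Galois and that $hK\subset M$ defines a morphism $p:Z\to X$.

Let $A$ be ample on $X\times X$ and let $0\ne P\in H^0(A^d)$. For general $z\in Z$ the leaf through $q(z)$ is Zariski dense. Hence the restriction of $P(p(z),\cdot)$ to that leaf vanishes at $q(z)$ to a finite order $n(P)$. Its derivative of order $n(P)$ along $\F$ is a non-zero holomorphic section $s_P$ of $(p,q)^*A^d\otimes q^*\KF^{n(P)}$.

The condition $n(P)\ge N$ has codimension at most
\[
 \sum_{j<N}h^0\big(Z,(p,q)^*A^d\otimes q^*\KF^{j}\big)=O\big(N(d+N)^2\big),
\]
whereas $h^0(A^d)$ grows like $d^4$. For large $d$ we can therefore choose $P$ with $n=n(P)\ge d^{5/4}$.

Work near a general point of $E'$. Choose coordinates $(x,u)$ near its image such that $u$ is a first integral and $q(E')=\{x=0\}$. As $\tau$ runs through the inertia group of $E'$ over $hK$, there are $a=e_{1,h}(E')$ distinct maps $q\circ\tau$. By \eqref{E:inner} they have the form $(x_i(z),u(z))$, with $x_1=x\circ q$ and the same $u(z)$. The functions $x_i$ are distinct and vanish to order $e(E')$ along $E'$.

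Since $p\circ\tau=p$, the function $(z,x)\mapsto P(p(z),(x,u(z)))$ vanishes to order $n$ on each graph $x=x_i(z)$. So it is divisible by $\prod_i(x-x_i)^n$, and $s_P$ is divisible by $\prod_{i>1}(x_1-x_i)^n$. Thus $s_P$ vanishes along $E'$ to order at least $n(a-1)e(E')$. Divide the divisor of $s_P$ by $n$ and let $d\to\infty$.
\end{proof}

\subsection{Gauges}
Let $V$ be the inductive limit of the spaces $\NS(Z)_\R$, over the smooth projective models $Z$ of all finite extensions $M$ of $K$. We divide the intersection form on $Z$ by $[M:K]$, so that it passes to $V$. The group $G$ acts on $V$. It preserves rational, nef and big classes, and $g\alpha\cdot g\beta=\Delta(g)\,\alpha\cdot\beta$ for a character $\Delta:G\to\Q_{>0}$.

A \emph{gauge} on a $G$-stable subset $\D'\subset\D$ is a family of measures $\mu_g=(t_g/t_1)\mu_1$, finite on $U$-orbits, and of numbers $c_g$, such that
\begin{equation}\label{E:gauge}
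 \int(e_{g,h}-1)\,d\mu_g\le c_g\qquad\text{for all }g,h\in G.
\end{equation}
It is \emph{homogeneous} if $\mu_{gh}(gA)=\chi(g)\mu_h(A)$ and $c_g=\chi(g)c_1$ for a character $\chi:G\to\R_{>0}$.

Every nef class $\theta\in V$ defines a gauge. On a model $Z\to X$ carrying $\theta$, give $\mu_1$-mass $e(E')\,\theta\cdot E'$ to the set of valuations above $E'$. This is consistent by the projection formula. Proposition \ref{P:ineq} and its translates give \eqref{E:gauge} with $c_g=\theta\cdot g\KF$. If $\theta\neq0$ is an \emph{eigenclass}, meaning that $g\theta=\lambda(g)\theta$ for all $g$, the gauge is homogeneous with $\chi=\Delta/\lambda$.

\subsection{From gauges to finiteness}
We say that $G$ is \emph{almost unramified} on $\D'$ if there is a finite union $S$ of $U$-orbits such that
\[
 I_1(\nu)=I_g(\nu)\qquad\text{for all }g\in G,\ \nu\in\D'\setminus(S\cup gS).
\]
An orbit is \emph{bad} if $I_h(\nu)\not\subset I_1(\nu)$ for some $\nu$ in it and some $h$. If there are finitely many bad orbits, their union serves as $S$.

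\begin{lemma}\label{L:contract}
For every finite union $\Sigma$ of bad orbits there is a constant $m$ such that $\mu_1(\Sigma)\le c_1+mc_g$ for all gauges and all $g\in G$.
\end{lemma}
\begin{proof}
The $U$-orbits in $G/U$ are finite. So there is a finite set $\mathcal L\subset G$, containing $1$, such that each $\nu\in\Sigma$ satisfies $I_h\not\subset I_1$ for some $h\in\mathcal L$. The set where $I_g\not\subset I_1$ has $\mu_1$-mass at most $c_1$. On the rest of $\Sigma$, \eqref{E:t} gives $t_1\le2\sum_{h\in\mathcal L}(e_{g,h}-1)t_g$. Take $m=2|\mathcal L|$.
\end{proof}

\begin{lemma}\label{L:fixed}
Suppose that $\D'$ carries a homogeneous gauge for which all but finitely many orbits have $\mu_1$-mass at least $\delta>0$. Then $G$ is almost unramified on $\D'$.
\end{lemma}
\begin{proof}
If $\chi$ is non-trivial, then $\inf c_g=0$. By Lemma \ref{L:contract}, the bad orbits have total mass at most $c_1$, so there are finitely many.

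If $\chi$ is trivial, we use a measured form of the Bergman--Lenstra principle \cite{BL}. By \eqref{E:t} and \eqref{E:gauge}, $\mu_g\{I_g\ne I_h\}\le3c_1$. Let $A_g=\{(\nu,I_g(\nu)):\nu\in\D'\}$ and $\Omega=\bigcup_gA_g$. Transport $\mu_g$ to $A_g$. These measures agree on overlaps by \eqref{E:t}, and define a $G$-invariant measure on $\Omega$. We have $\|1_{A_g}-1_{A_1}\|_2^2\le6c_1$.

Thus the isometric action of $G$ on the affine Hilbert space $1_{A_1}+L^2(\Omega)$ has a bounded orbit. Its circumcenter $f=1_{A_1}+\phi$ is fixed. The $U$-orbits in $\Omega$ are open, so we may regard $f$ as a locally constant $G$-invariant function on the support of the measure.

Let $S$ consist of the orbits of mass less than $\delta$, together with the projections of those $U$-orbits in $\Omega$ of mass at least $\delta$ on which $|\phi|\ge1/2$. It is a finite union of orbits. Suppose that $\nu\notin S\cup gS$ and $I_1(\nu)\ne I_g(\nu)$. By symmetry we may assume $t_g(\nu)\ge t_1(\nu)$. The $U$-orbit of $(\nu,I_g(\nu))$ then has mass at least $\delta$ and is disjoint from $A_1$. On it,
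\[
 \phi=f(\nu,I_g(\nu))=f(g^{-1}\nu,I_1(g^{-1}\nu))>1/2 .
\]
This contradicts $\nu\notin S$.
\end{proof}

Both lemmas are formal. They apply unchanged to the places of a $G$-stable algebraically closed subfield of transcendence degree one.

\section{Proof of Theorem \ref{T:etale}}\label{S:etale}

We first prove that, after replacing $K$ by a finite extension if necessary, $G$ is almost unramified on $\D$.

\subsection{Nef eigenclasses}

\begin{prop}\label{P:eigen}
If $V$ contains a nef eigenclass $\theta$ which is big or rational, then $G$ is almost unramified on $\D$, after a finite extension of $K$.
\end{prop}
\begin{proof}
The class $\theta$ is $U$-invariant, so after blowing up we may assume that it lies on $X$. If it is big, then $\theta\cdot E\ge\delta>0$ for all but finitely many curves $E$, and Lemma \ref{L:fixed} applies. The same is true if $\theta$ is rational and orthogonal to only finitely many curves.

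In the remaining case $\theta^2=0$ and infinitely many curves are orthogonal to $\theta$. By the Hodge index theorem, the numerical relations among them give infinitely many disjoint effective divisors proportional to $\theta$. So $\theta$ is proportional to the fiber of a fibration \cite[Theorem 2.1]{To}. Let $k\subset K$ be the function field of the base, which we take algebraically closed in $K$. Then $G$ preserves $\bar k$. After a base change, Abhyankar's lemma lets us assume that the non-invariant components of the fibers are reduced. Lemma \ref{L:fixed} applies to the horizontal valuations, and it remains to treat the vertical ones.

Let $\bar\D$ be the set of restrictions $\bar\nu$ to $\bar k$ of the vertical $\nu\in\D$. If $z$ is a place of a finite extension $k'$ of $k$, give mass $e(z/k)/[k':k]$ to the places of $\bar k$ above $z$. The resulting measures $\bar\mu_g$ are homogeneous, with $\chi(g)=[k':gk]/[k':k]$ for $k'\supset k\cdot gk$.

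As the fibers are reduced along $\D$, the map $I_h(\nu)\to I_h(\bar\nu)$ is onto. Hence $e_{1,h}(\bar\nu)\le e_{1,h}(\nu)$. The measure $\mu_1$ of an ample divisor on $X$, restricted to the vertical valuations, pushes forward to a $U$-invariant measure of mass at least $1$ on each orbit of $\bar\D$. So it dominates $\bar\mu_1$. This proves \eqref{E:gauge} for $\bar\mu_1$, and then for all $\bar\mu_g$ by homogeneity. By Lemma \ref{L:fixed}, $G$ is almost unramified on $\bar\D$.

Finally, suppose $I_1(\bar\nu)=I_g(\bar\nu)$. An element $\tau\in I_g(\nu)$ fixes a local parameter $x\in k$, and it fixes a local first integral $u$ by \eqref{E:inner}. Since $(x,u)$ are coordinates on $X$, it fixes $K$. So $I_g(\nu)\subset I_1(\nu)$, and equality follows by symmetry.
\end{proof}

\subsection{Negative rational eigenvalues}\label{SS:tame}
Assume that every singularity has eigenvalue ratio in $\Q_{<0}$. After blowing up nodes, the invariant curves $D_i$ are smooth. By the Camacho--Sad formula, $(\sum a_iD_i)^2$ is a sum of terms $\ell a_i^2$ and $\ell a_i^2+2a_ia_j+\ell^{-1}a_j^2$ with $\ell<0$. So the intersection matrix of the $D_i$ is negative semi-definite.

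If it is not definite, there is a non-zero effective divisor $D_0=\sum a_iD_i$ orthogonal to every $D_i$. It is nef. Moreover $D_0\cdot gD_0=0$, because $gD_0$ is supported on invariant curves. By the Hodge index theorem $D_0$ is an eigenclass, and Proposition \ref{P:eigen} applies.

Assume now that the matrix is definite. Let $V_0\subset V$ be the $G$-stable space of classes orthogonal to all invariant curves on all models. Averaging over $U$ gives a projection $\pr:V_0\to V_0^U$. Since exceptional curves are invariant, $V_0^U\subset\NS(X)_\R$. Choose a nef and big class $H\in V_0^U$. As in \cite{BFJ,Ca}, the maps $g/\sqrt{\Delta(g)}$ act isometrically on the hyperbolic space attached to the Hilbert completion of $V_0$.

If $G$ fixes a class of positive square in $V_0^U$, we are done. Indeed, up to sign this class is big, and the positive part of its Zariski decomposition is a nef and big eigenclass. This happens if $(gH)^2/(gH\cdot H)$ is bounded away from zero. In that case the Hodge index theorem bounds $\Delta$ from below, so $\Delta=1$ and the orbit of $H$ is bounded. Its circumcenter is fixed by $G$, and lies in $V_0^U$ because it is fixed by $U$.

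We may thus assume that there is no such fixed class, and that $(g_nH)^2/(g_nH\cdot H)\to0$ for some sequence $g_n$. Consider the convex cone
\[
 \Theta=\Big\{\theta\in V_0^U\text{ nef}:\ \sum_{E\text{ bad}}\theta\cdot E\le\theta\cdot\KF\Big\}.
\]
Since $cH-\KF$ is pseudo-effective for large $c$, Lemma \ref{L:contract} gives, for $h_n\in G$,
\begin{equation}\label{E:Theta}
 \theta_n\in V_0\text{ nef},\quad\pr\theta_n\to\theta,\quad\theta_n\cdot h_nH\to0\quad\Longrightarrow\quad\theta\in\Theta .
\end{equation}
Take $\theta_n=g_nH/(g_nH\cdot H)$. Then $\theta_n\cdot H=1$, so $\Theta\ne0$. If $\Theta$ contains a big class, there are finitely many bad curves and we are done. Otherwise $\Theta=\R_{\geq0}\xi$ with $\xi^2=0$.

We claim that $\xi$ is an eigenclass. For $g\in G$, the numbers $g\theta_n\cdot H$ are bounded, and \eqref{E:Theta} applies to $g\theta_n$ with $h_n=gg_n$. So $g\theta_n\cdot\xi\to0$. It follows that $\theta_n\cdot(\xi+g^{-1}\xi)\to0$. The nef class $\xi+g^{-1}\xi$ is therefore not big, and $g\xi=\lambda(g)\xi$.

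Next we show that $\lambda$ is trivial. Suppose $\lambda(g)<1$. If $\Delta(g)=\lambda(g)^2$, then $g$ preserves the horospheres centered at $\xi$, and $g^nH\cdot H=O(n^2\lambda(g)^n)$. By \eqref{E:Theta}, $H\in\Theta$, a contradiction. Otherwise $g$ is loxodromic. Its second fixed point $\xi'$ is a limit of positive multiples of the nef classes $g^jH$, and $\xi'\cdot g^nH=\lambda(g)^n\,\xi'\cdot H\to0$. Approximating $\xi'$ in \eqref{E:Theta} gives $\pr\xi'\in\Theta$. This contradicts $\xi'\cdot\xi>0$.

The $G$-fixed vectors of $V_0^U$ form a rational subspace containing $\xi$. The form on it is negative semi-definite, with kernel $\R\xi$. So a multiple of $\xi$ is rational, and Proposition \ref{P:eigen} applies.

\subsection{Other eigenvalues}
Assume that some singularity is a saddle-node or has eigenvalue ratio $\ell\notin\Q$. Every sufficiently large finitely generated ring $R\subset\C$ then has a maximal ideal $\mathfrak p$, of residue characteristic $p$, modulo which $\F$ is not $p$-closed. If $\ell\notin\Q$, use Chebotarev's theorem to arrange $\ell^p\neq\ell$, and look at linear parts. A saddle-node is generated, up to any fixed order, by $v=y\partial_y+w(x)\partial_x$ with $w$ of order $j+1\geq2$. Here $v^p=y\partial_y+O(x^{pj+1})\partial_x$ is not proportional to $v$.

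Fix an ultrafilter on the set of these pairs $(R,\mathfrak p)$ which contains $\{R\supset R_0\}$ for every finitely generated $R_0$. Along it $p\to\infty$, and any finite amount of geometric data has good reduction.

Let $v$ and $\omega$ be local generators of $T_\F$ and $N^*_\F$. Modulo $\mathfrak p$, the functions $\psi=\omega(v^p)$ define a divisor in $|p\KF+N_\F|$. The form $\omega/\psi$ is closed \cite[Proposition 4.4]{MP}. So the multiplicity of this divisor along a non-invariant curve $E$ is $pb_E$ for an integer $b_E\geq0$. Pass to the limit along the ultrafilter. Intersecting with ample classes shows that $B=\sum b_EE$ is a finite sum and that $\KF-B$ is pseudo-effective.

Let $q_1,q_2:Z\to X$ be a resolution of a correspondence, with foliation $\F_Z$. Let $E'\subset Z$ be a non-invariant curve, with images $E_i$ and ramification indices $e_i$. The lifts $v_i$ of the local generators satisfy $v_1=fv_2$, where $f$ has order $e_2-e_1$ along $E'$. The lifts of the forms $\omega$ differ by a unit. By $p$-linearity, $q_1^*\psi$ and $f^pq_2^*\psi$ differ by a unit (compare \cite{Me}). Hence
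\[
 e_1(1+b_{E_1})=e_2(1+b_{E_2}).
\]
So $B_Z=\sum_{E'}(e_i(1+b_{E_i})-1)E'$ does not depend on $i$.

Write $K_{\F_Z}=q_i^*\KF+R_i$. The divisor $R_i$ is effective, with coefficient $e_i-1$ along non-invariant curves and $0$ along uncontracted invariant curves \cite[Lemma 10.11 and its proof]{LPRT}. Therefore
\[
 K_{\F_Z}-B_Z=q_i^*(\KF-B)+J_i,\qquad J_i=R_i+q_i^*B-B_Z,
\]
with $J_i$ effective and $q_i$-exceptional. Let $\KF-B=P+B'$ be the Zariski decomposition. The uniqueness of the Zariski decomposition on $Z$ gives
\[
 q_1^*P\equiv q_2^*P,\qquad q_1^*(B+B')+R_1=q_2^*(B+B')+R_2 .
\]
If $P\not\equiv0$, it is a rational nef eigenclass and Proposition \ref{P:eigen} applies.

If $P\equiv0$, there are $m>0$, a unitary flat line bundle $L$, and a section $\eta$ of $\KF^m\otimes L$ with divisor $m(B+B')$. The leafwise differentials $q_1^*\eta$ and $q_2^*\eta$ have the same divisor, so their ratio is locally constant. Suppose that neither $E_i$ lies in $B+B'$. Near general points of $E_i$ choose coordinates $(x_i,u_i)$ such that $u_i$ is a first integral, $E_i=\{x_i=0\}$, and $\eta=dx_i^m$ along the leaves. On $Z$ we get $x_2=cx_1$ and $u_2=\phi(u_1)$, with $c$ constant and $\phi$ invertible. As $(q_1,q_2)$ is generically injective, $e_1=e_2=1$. So $G$ is almost unramified, with $S$ given by the components of $B+B'$.

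\subsection{The \'etale tower}\label{SS:tower}
The following is a more precise form of Theorem \ref{T:etale}.

\begin{prop}\label{P:tower}
There are a compact normal subgroup $N\subset G$ and a smooth quasi-projective surface $Y$, with a foliation commensurable with $\F$, such that $\tilde K=\bar K^N$ is Galois over $\C(Y)$ and the following holds. A divisorial valuation of $\C(Y)$ is unramified in $\tilde K$ if it has a center on $Y$, and is infinitely ramified otherwise.
\end{prop}
\begin{proof}
We know that $G$ is almost unramified, with exceptional set $S$. Let $\mathcal B$ be the union of the groups $I_g(\nu)$ with $\nu\notin gS$. It is stable under conjugation. For a given $\nu$, these groups all coincide, and they lie in $U$ if $\nu\notin S$. Since $S$ is a finite union of $U$-orbits, $\mathcal B$ is relatively compact. Lemma \ref{L:dietz} gives a compact normal subgroup $N\supset\mathcal B$.

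Let $X'$ be a smooth projective model of $\bar K^{NU}$. The Galois extension $\tilde K$ is ramified over only finitely many curves of $X'$, and we may assume that they have simple normal crossings. Let $D$ be the union of those which are infinitely ramified.

At a crossing on $D$, the local inertia group is an infinite quotient of $\hat\Z^2$. A valuation taking the values $(a,b)$ on the two local equations has inertia group generated by the image of $(a,b)$. This image has finite order on at most one ray of the open quadrant. Extract that ray by blowing up crossings. After this, every divisorial valuation centered on $D$ is infinitely ramified.

The local inertia groups at points of $X'\setminus D$ are finite and form finitely many conjugacy classes. Choose an open normal subgroup of $\Gal(\tilde K/\C(X'))$ meeting them trivially. Let $Y$ be a resolution of the normalization of $X'\setminus D$ in its fixed field.
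\end{proof}

For $g\in G$, the field $\C(Y)\cdot g\C(Y)$ lies in $\tilde K$. So it defines two finite \'etale covers of $Y$. The same divisorial valuations have centers on both, namely the finitely ramified ones. The birational map between the covers is therefore proper. This proves Theorem \ref{T:etale}. \qed

\section{Transverse structures from \'etale correspondences}\label{S:structure}

\begin{prop}\label{P:structure}
If $G$ is not compact, then $\F$ is transversely projective.
\end{prop}

We now take $K=\C(Y)$ and write $Y=X\setminus D$, where $D$ has simple normal crossings. If $\tilde K/K$ is finite, then $G/N$ is an infinite group of birational symmetries and (CF) applies. So assume that $\tilde K/K$ is infinite.

Each finite subextension $M$ defines an \'etale cover $Y_M$, with the same logarithmic Kodaira dimension $\bar\kappa$ as $Y$. By Proposition \ref{P:tower}, $G$ acts on the logarithmic $1$-forms and on the logarithmic pluricanonical forms of the tower $(Y_M)$.

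Suppose that $G$ preserves a fibration whose general fiber in $Y_M$ is not hyperbolic. The fibers have a canonical rational projective structure: the standard one on $\Pj^1$ or $\C$, and the one given by the invariant differential on $\C^*$ or on an elliptic curve. \'Etale covers respect these structures. So Lemma \ref{L:criteria} proves the proposition in this case.

\subsection{Logarithmic Kodaira dimension at most one}
If $\bar\kappa=1$, the logarithmic Iitaka fibration is of the kind just described. Assume $\bar\kappa\le0$, and run the minimal model program for $(X,D)$.

Suppose that it ends with a Mori fibration over a curve. The general fiber in $Y$ is $\Pj^1$ or $\C$, so the tower $\tilde K/K$ is induced by a tower over the base. If $G$ did not preserve the fibration, some $Y_M$ would contain a simply connected curve dominating the base. The tower would split over that curve, and so would be finite. Hence $G$ preserves the fibration, and we are done.

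Otherwise the program ends with a log canonical pair $(X',D')$ which is Fano or Calabi--Yau. For such a pair $\pi_1(X'_{\rm reg}\setminus D')$ is virtually nilpotent \cite[Theorem A and the remark after it]{GLM}. So is its quotient $\pi_1(Y)$. The first Betti numbers of the $Y_M$ are then bounded, and they are not all zero because the tower is infinite. Thus the logarithmic $1$-forms of the tower make up a non-zero finite-dimensional $G$-module $W$ of closed forms.

If the forms in $W$ are pointwise proportional, they define an invariant fibration over a curve with $\bar\kappa\ge0$. Since $\bar\kappa(Y_M)\geq\bar\kappa(\text{fiber})+\bar\kappa(\text{base})$ \cite{Ka}, the fibers are not hyperbolic.

If they are not, then $W$ has a basis $\alpha,\beta$, because $h^0(K_X+D)\leq1$ at every level of the tower. Let $v$ be tangent to $\F$ and put $x=\alpha(v)/\beta(v)$. If $x$ is constant, a form in $W$ defines $\F$. Otherwise $G$ acts on $x$ by M\"obius transformations, so it preserves the fibration $x$. The ratio $\alpha/\beta$ along the fibers gives them an invariant rational projective structure, unless it is constant on them. In that case the primitives of the forms in $W$ give one. Lemma \ref{L:criteria} applies.

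\subsection{Logarithmic general type}
Let $(X^c,D^c)$ be the log canonical model of $(X,D)$, and let $Y^0=X^c_{\rm reg}\setminus D^c$. A klt point of this pair has finite local fundamental group. So its fiber in $X$ is disjoint from $D$, by Proposition \ref{P:tower}. That fiber is a point or a tree of rational curves, hence the tower is \'etale over the point.

By the logarithmic ramification formula, the log canonical model of $Y_M$ is the normalization of $X^c$ in $M$. Thus the log canonical model of a correspondence is finite and crepant over $(X^c,D^c)$ through both projections. It restricts to a finite \'etale correspondence of $Y^0$.

The pair $(X^c,D^c)$ has a unique K\"ahler--Einstein metric, which is smooth and of finite volume on $Y^0$ \cite{BG}. By uniqueness, the correspondences are local isometries. Let $A$ be the group of holomorphic isometries of the universal cover of $Y^0$ which preserve $\F$. It is a Lie group acting properly, and $\Gamma=\pi_1(Y^0)$ is a lattice in it. The correspondences give infinitely many double cosets of $\Gamma$. So $A$ is not discrete. Its Lie algebra $\mathfrak a\ne0$ is a local system of holomorphic Killing fields on $Y^0$.

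Near a point where $X^c$ and $D^c=\{y=0\}$ are smooth, the metric is quasi-isometric to $|dx|^2+|dy|^2/(|y|^2\log^2|y|)$ \cite[Theorem B]{GW}. Its curvature is bounded there, by the Evans--Krylov and Schauder estimates in quasi-coordinates. By the Jacobi equation, a Killing field grows at most exponentially with distance. So, on sectors, the elements of $\mathfrak a$ have the form
\begin{equation}\label{E:growth}
 a\,\partial_x+b\,y\partial_y,\qquad a,b=O\big(|\log|y||^C\big).
\end{equation}
Their coefficients thus have moderate growth and finite-dimensional monodromy. A single-valued rational expression in these coefficients and their derivatives is therefore meromorphic in codimension one on $X^c$, and hence rational.

Suppose that $\mathfrak a$ is not tangent to $\F$. On the local leaf spaces it spans a complex Lie algebra of vector fields, of dimension $1$, $2$ or $3$ by Lie's classification. In the first two cases this algebra has a distinguished line, which defines a transverse affine structure. In the third case it defines a transverse projective structure. The connection form, or the Schwarzian derivative, is rational by the previous paragraph. So $\F$ is transversely projective.

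It remains to exclude that $\mathfrak a$ is tangent to $\F$. The subgroup $\Gamma A^0$ is open in $A$. So $\Gamma\cap A^0$ is a lattice in $A^0$, and the $A^0$-orbits project to closed submanifolds of $Y^0$ of finite volume. If the general orbit has real dimension two, these are invariant complex curves of finite area. By the theorems of Bishop and Remmert--Stein they are algebraic, contradicting (J).

If the general orbit has real dimension one, the ratio of two fields in $\mathfrak a$ is real and meromorphic, hence constant. So $\dim\mathfrak a=1$. As $A^0$ is a circle or a line with a $\Gamma$-invariant lattice, $\Gamma$ acts on $\mathfrak a$ by $\pm1$. By \eqref{E:growth} we obtain a non-zero vector field, tangent to the boundary, on a cover of $(X^c,D^c)$ of degree at most two. That cover is a log canonical pair with ample log canonical divisor, so its automorphism group is finite. This contradiction proves Proposition \ref{P:structure}. \qed

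\section{Proofs of Theorems \ref{T:surface} and \ref{T:proj}}\label{S:proofs}

Arithmetic foliations have infinitely many Hecke correspondences. By Proposition \ref{P:structure}, Theorem \ref{T:surface} follows from Theorem \ref{T:proj}. So let $\F$ be as in Theorem \ref{T:proj}, with $G$ non-compact.

The transverse projective structure is unique on every cover \cite[Lemma 3.4]{LPRT}, so correspondences preserve it. By \cite{LPT} (see \cite[Theorem 6.1]{LPRT}), $\F$ is the pull-back of a Riccati foliation over a curve, or of a tautological Riccati foliation over a polydisk Shimura orbifold.

\subsection{Riccati foliations over curves}
In the first case $X$ is a surface, since $\F$ is purely transcendental. We may assume that $K=k(y)$ and that $\F$ is given by a $\PGL_2$-connection $\nabla$ over the function field $k$ of a curve. Let $\mathcal G$ be its differential Galois group. If $\mathcal G^0$ were abelian, $\F$ would be virtually transversely additive. So $\mathcal G$ is $\Aff(\C)$ or $\PGL_2(\C)$. It is connected and has trivial centralizer.

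On a correspondence the two pull-backs of $\nabla$ are birationally gauge equivalent. The two induced fibrations coincide, for otherwise $\nabla$ would become trivial on a curve dominating the base. So $G$ preserves $\bar k$. The gauge equivalence is horizontal, hence defined over $\bar k$, and it is unique because the centralizer of $\mathcal G$ is trivial. Thus $G$ acts on $\bar k(y)$, and the action of an element is determined by its action on $\bar k$.

Take $N$ from Proposition \ref{P:tower}. The Riccati equation descends to $\bar k^N$, which is ramified over only finitely many points of the base of $Y$. Passing to a suitable curve in this tower, we may assume that $k=\C(C)$, where the places of $C$ are unramified in $\bar k^N$ and its punctures are infinitely ramified. Every self-correspondence of $\F$ then covers an \'etale correspondence of $C$, and is determined by it.

Their lifts to the universal cover of $C$ form a group $\Lambda$. It commensurates $\Gamma=\pi_1(C)$, and $[\Lambda:\Gamma]=\infty$. By (CF), $\Gamma$ is not normal in $\Lambda$. In particular $C$ is not simply connected.

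The points of $C$ where $\nabla$ is not locally meromorphically trivial lift to a discrete $\Lambda$-invariant set. If this set were non-empty, $\Gamma$ would have finite index in its stabilizer. So it is empty. If $C$ is elliptic, or if $C=\C^*$ and $\nabla$ has regular singularities, then $\mathcal G$ is abelian, which is excluded. If $C=\C^*$ and $\nabla$ is irregular, an element $z\mapsto az+b$ of $\Lambda$ multiplies the largest slope of $\nabla$ by $|a|$, where $a\in\Q^*$. Then $a=\pm1$ and $\Gamma$ is normal, which is also excluded.

So $C$ is hyperbolic and $\Lambda$ is dense in $\PSL_2(\R)$. By Margulis' criterion \cite[Chapter IX]{Ma}, $\Gamma$ is arithmetic. By density, there is no $\Lambda$-equivariant choice of horodiscs at a non-empty set of cusps, since such a family would be locally finite.

An irregular cusp of slope $s$ in the coordinate $e^{2\pi iz}$ would carry the intrinsic horodisc $s\operatorname{Im}z>1$. So $\nabla$ has regular singularities, and its monodromy $\rho:\Gamma\to\PGL_2(\C)$ has Zariski closure $\mathcal G$. The unique gauge equivalences extend $\rho$ to a homomorphism on $\Lambda$.

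Suppose $\mathcal G=\Aff(\C)$. The linear part of $\rho$ has infinite image. It yields a non-zero homomorphism $\alpha:\Gamma\to\R$ with $\alpha(h\gamma h^{-1})=\alpha(\gamma)$ whenever $h\in\Lambda$ and both sides are defined. If $\alpha(\gamma)\neq0$ for a parabolic element $\gamma:z\mapsto z+1$, we get the intrinsic horodisc $|\alpha(\gamma)|\operatorname{Im}z>1$. So $\alpha$ is represented by a unique harmonic form on the compactification of $C$. The lift of this form to $\Hj$ is invariant under $\Lambda$, hence under $\PSL_2(\R)$. It must vanish, a contradiction.

Thus $\rho(\Gamma)$ is Zariski dense. Let $E$ be its adjoint trace field. By \cite{Vi}, $\rho(\Lambda)\subset\mathbf H(E)$ for an $E$-form $\mathbf H$ of $\PGL_2$. By \cite[Lemma 4.1]{Ti}, some embedding of $E$ in a local field makes $\rho(\Gamma)$ unbounded.

We now use Margulis' superrigidity for commensurators (\cite[Chapter VII]{Ma}, \cite{AB}). It says that a homomorphism from $\Lambda$ to an adjoint absolutely simple group over a local field extends continuously to $\PSL_2(\R)$ if the image of $\Gamma$ is Zariski dense and unbounded. So a Galois conjugate of $\rho$ is the standard representation of $\Gamma$. In other words, $\rho$ is conjugate to some $\rho_\sigma$. A connection with regular singularities is determined by its monodromy, and therefore $\F$ is arithmetic.

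\subsection{Riccati foliations over Shimura varieties}
In the second case, after passing to a cover, $\F$ is the pull-back of the horizontal foliation under a map
\[
 \varphi:X\dashrightarrow\Gamma\backslash(\Hj^r\times\Pj^1),
\]
with $\Gamma\subset PB^\times$ as in the introduction. By pure transcendence, $\varphi$ is generically finite onto its image. Let $(z_1,\dots,z_r,w)$ be its multivalued lift and $\Pi\subset\Gamma$ its monodromy group.

We apply two results of \cite{LPRT} to general curves. First, a non-constant equivariant holomorphic map from the universal cover of a quasi-projective curve to $\Hj$ has Zariski dense monodromy \cite[Proposition 5.5]{LPRT}. Second, there is at most one non-constant equivariant holomorphic map to $\C\setminus\R$ with given monodromy in $\PSL_2(\R)$ \cite[Theorem 5.10 and Remark 5.12]{LPRT}.

Some $z_i$ is non-constant, since $\F$ has no rational first integral. So $\Pi$ is Zariski dense in each factor of $\mathbf G=\operatorname{Res}_{E/\Q}PB^\times$, and every $z_i$ is non-constant. After a finite cover, the Zariski closure $\mathbf G'$ of $\Pi$ in $\mathbf G$ is connected. By Goursat's lemma it is a product of diagonals over $\C$. Hence $\mathbf G'=\operatorname{Res}_{E'/\Q}PB'^\times$ for a quaternion algebra $B'$ over a subfield $E'$ of $E$. Coordinates $z_i$ belonging to the same diagonal have conjugate monodromies, so they differ by a fixed M\"obius transformation. Thus $\varphi$ factors through the Riccati bundle attached to $B'$, and we may assume $\mathbf G'=\mathbf G$.

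Let $\tilde W\subset\Hj^r\times\Pj^1$ be the irreducible component of the preimage of $\overline{\varphi(X)}$ containing the image of $(z,w)$. Let $\tilde T\subset\Hj^r$ be its projection, and let $\Lambda$ be the stabilizer of $\tilde W$ in $PB^\times$.

On a correspondence the two monodromy representations are conjugate, through $\rho_\sigma$, in $\PGL_2(\C)$. By Zariski density the conjugating element is unique, so it is some $h\in PB^\times$. The two developing maps $w$ differ by $h$, and so do the maps $z_i$, by the uniqueness recalled above. Thus $h\in\Lambda$. Each double coset $\Pi h\Pi$ comes from finitely many correspondences, because $\varphi$ is generically finite. So $[\Lambda:\Pi]=\infty$.

The group $\Pi$ has finite index in the stabilizer of $\tilde T$ in $\Gamma$, and algebraic subvarieties of $\Gamma\backslash\Hj^r$ have finite volume. So $\Pi\backslash\tilde T$ has finite volume, and $\Lambda$ is not discrete in $\PSL_2(\R)^r$. The Lie algebra of its closure is normalized by $\Pi$, so the closure contains a factor. Then $\tilde T$ contains a coordinate half-plane, whose image in $\Gamma\backslash\Hj^r$ is dense because $\Gamma$ is irreducible. Hence $\tilde T=\Hj^r$, the group $\Pi$ has finite index in $\Gamma$, and $\Lambda$ is dense in $\PSL_2(\R)^r$.

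If $\tilde W=\Hj^r\times\Pj^1$, then $\F$ is arithmetic of the first kind. Otherwise $\tilde W$ is a multisection. Suppose that $B$ is ramified at $\sigma$. The closure of $\Lambda$ in $\PSL_2(\R)^r\times\mathrm{PSU}(2)$ surjects onto the first factor, and hence contains it. Then $\tilde W$ is horizontal, which is impossible. So $\sigma$ is the $i$-th split place for some $i$. The fiber of $\tilde W$ over a general point $z$ is finite and invariant under the rotations about $z_i$. It lies in $\{z_i,\bar z_i\}$, and by holomorphy $\tilde W=\{w=z_i\}$. Thus $\F$ is arithmetic of the second kind. This proves Theorems \ref{T:surface} and \ref{T:proj}. \qed

\subsection{Proof of Corollary \ref{C:min}}
Replace $\F$ by its transcendental part. It lives on a surface, or is transversely projective by \cite[Lemma 3.5]{LPRT}. So $G$ is compact. Let $(X_0,\F_0)$ be a model of $\bar K^G$.

The transcendental part of $\F'$ is commensurable with $\F$. Its function field is therefore a subfield $L\subset\bar K$ with $\Gal(\bar K/L)\subset G$. The inclusion $\bar K^G\subset L$ gives $\pi$. Any other such map factors through the transcendental part of $\F'$, and so gives an embedding $\bar K^G\to L$ respecting the foliations. This embedding extends to an element of $G$, so it is the inclusion. \qed

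\subsection{Proof of Corollary \ref{C:ode}}
The germ $\gamma=(x,y,y')$ is Zariski dense in the surface $\{P=0\}$. For each $\varphi$, the Zariski closure of $(\gamma,\gamma\circ\varphi)$ is a surface dominating both factors. The two pulled-back foliations are tangent to a Zariski dense germ, so they coincide. Infinitely many $\varphi$ give infinitely many self-correspondences, and Theorem \ref{T:surface} applies. \qed

\begin{thebibliography}{LPRT}

\bibitem[AB]{AB} N. A'Campo and M. Burger, \emph{R\'eseaux arithm\'etiques et commensurateur d'apr\`es G. A. Margulis}, Invent. Math. 116 (1994).

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. 141 (2008).

\bibitem[BG]{BG} R. Berman and H. Guenancia, \emph{K\"ahler--Einstein metrics on stable varieties and log canonical pairs}, Geom. Funct. Anal. 24 (2014).

\bibitem[BL]{BL} G. Bergman and H. Lenstra, \emph{Subgroups close to normal subgroups}, J. Algebra 127 (1989).

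\bibitem[BM]{BM} F. Bogomolov and M. McQuillan, \emph{Rational curves on foliated varieties}, in Foliation theory in algebraic geometry, Springer, 2016.

\bibitem[Bo]{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

\bibitem[Br]{Br} M. Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem[Ca]{Ca} S. Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. 174 (2011).

\bibitem[CF]{CF} S. Cantat and C. Favre, \emph{Sym\'etries birationnelles des surfaces feuillet\'ees}, J. Reine Angew. Math. 561 (2003).

\bibitem[CFN]{CFN} G. Casale, J. Freitag and J. Nagloo, \emph{Ax--Lindemann--Weierstrass with derivatives and the genus $0$ Fuchsian groups}, Ann. of Math. 192 (2020).

\bibitem[FM]{FM} J. Freitag and R. Moosa, \emph{Finiteness theorems on hypersurfaces in partial differential-algebraic geometry}, Adv. Math. 314 (2017).

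\bibitem[FP]{FP} C. Favre and J. V. Pereira, \emph{Foliations invariant by rational maps}, Math. Z. 268 (2011).

\bibitem[FS]{FS} J. Freitag and T. Scanlon, \emph{Strong minimality and the $j$-function}, J. Eur. Math. Soc. 20 (2018).

\bibitem[GLM]{GLM} C. Gachet, Z. Liu and J. Moraga, \emph{Fundamental groups of log Calabi--Yau surfaces}, arXiv:2312.03981.

\bibitem[GW]{GW} H. Guenancia and D. Wu, \emph{On the boundary behavior of K\"ahler--Einstein metrics on log canonical pairs}, Math. Ann. 366 (2016).

\bibitem[Ka]{Ka} Y. Kawamata, \emph{Addition formula of logarithmic Kodaira dimensions for morphisms of relative dimension one}, in Proc. Internat. Sympos. Algebraic Geometry (Kyoto, 1977), Kinokuniya, 1978.

\bibitem[LPRT]{LPRT} F. Lo Bianco, J. V. Pereira, E. Rousseau and F. Touzet, \emph{Rational endomorphisms of codimension one holomorphic foliations}, arXiv:2007.12541.

\bibitem[LPT]{LPT} F. Loray, J. V. Pereira and F. Touzet, \emph{Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. 3 (2016).

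\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Me]{Me} W. Mendson, \emph{Arithmetic aspects of the Jouanolou foliation}, arXiv:2305.06251.

\bibitem[Mo]{Mo} S. Mochizuki, \emph{Correspondences on hyperbolic curves}, J. Pure Appl. Algebra 131 (1998).

\bibitem[MP]{MP} W. Mendson and J. V. Pereira, \emph{Codimension one foliations in positive characteristic}, arXiv:2207.08957.

\bibitem[Ti]{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\bibitem[To]{To} B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000).

\bibitem[Vi]{Vi} E. B. Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Math. USSR Izv. 5 (1971).

\end{thebibliography}
\end{document}
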